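\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\fF}{\mathfrak F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wind}{wind}

\title{\bf Free spanning forests of multiply-connected planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Angel, Hutchcroft, Nachmias, and Ray (\emph{Geom.\ Funct.\ Anal.}, 28(4):879--942, 2018) used planar duality to prove that the free uniform spanning forest of a simply connected unimodular random planar map is connected. We show that this does not extend to all unimodular planar graphs, and that it fails even for a planar Cayley graph. More precisely, if a triangulation of a closed surface is lifted to a Schottky cover and subdivided sufficiently many times, then its forest is connected when the limit set has Hausdorff dimension less than $3/4$, and has infinitely many components when the dimension is greater than $3/4$.
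\end{abstract}

\section{Introduction}

The \textbf{free uniform spanning forest} (FUSF) of an infinite, connected, locally finite graph is the weak limit of the uniform spanning trees of an exhaustion of the graph by finite connected subgraphs. Although it is a limit of trees, it need not be connected: Pemantle \cite{Pem} proved that the FUSF of $\Z^d$ is connected if and only if $d\le4$. For the closely related \emph{wired} forest, Benjamini, Lyons, Peres, and Schramm \cite{BLPS} characterised connectivity on every graph in terms of intersections of random walks. The free forest is much less well understood. See \cite{LP} for background.

The main positive results concern planar graphs. Answering a question from \cite{BLPS}, Hutchcroft and Nachmias \cite{HN19} proved that the FUSF is connected on every bounded degree graph that is embedded in the plane without accumulation points. Angel, Hutchcroft, Nachmias, and Ray \cite{AHNR} proved the same for every simply connected unimodular random planar map of finite expected degree. Both proofs use the duality between the free forest of a map and the wired forest of its dual, which breaks down when the map is not simply connected.

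In the other direction, Pete and Tim\'ar \cite{PT} discovered that the FUSF can be disconnected on the product of a regular tree with a finite graph. Bursics, Greb\'ik, and Vidny\'anszky \cite{BGV} have since obtained disconnected examples among the Cayley graphs of free groups. The graphs of Pete and Tim\'ar are not planar, and the introduction of \cite{PT} leaves open the possibility that the FUSF is connected on every quasi-transitive, or even every unimodular random, planar graph.

In this paper we settle this problem in the negative, and locate the transition between the two behaviours in a natural family of planar triangulations. Given a simple triangulation $T$ of an oriented surface, let $|T|$ be the Riemann surface obtained by making every face an equilateral triangle. The \textbf{refinement} of $T$ is formed by cutting each face into four equilateral triangles, and we write $T_n$ for the result of refining $n$ times. We call $T$ a \textbf{Schottky triangulation} if $|T|$ is conformally identified with the domain of discontinuity $\Omega=\hC\setminus\Lambda$ of a Schottky group $\Gamma$ of rank at least two, in such a way that $\Gamma$ acts by automorphisms of $T$. Such a triangulation is planar and quasi-transitive, and its space of ends is the Cantor set $\Lambda$. Every simple triangulation of a closed oriented surface of genus at least two is covered by one; see Section~\ref{sec:schottky}.

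\begin{theorem}\label{thm:main}
Let $T$ be a Schottky triangulation whose limit set $\Lambda$ has Hausdorff dimension $\delta$.
\begin{enumerate}
\item If $\delta<3/4$, then for all sufficiently large $n$ the FUSF of $T_n$ is connected almost surely.
\item If $\delta>3/4$, then for all sufficiently large $n$ the FUSF of $T_n$ has infinitely many components almost surely.
\end{enumerate}
\end{theorem}

We prove nothing when $\delta=3/4$, and we do not obtain an explicit bound on $n$. A quantitative form of the theorem is given in Theorem~\ref{thm:exponent}.

Our starting point is the idea of Hutchcroft \cite{Hut} that harmonic Dirichlet functions on a triangulation of an arbitrary, possibly infinitely connected, domain can be matched with those on the domain itself by piecewise-affine extension. We apply this idea to multivalued functions, in a setting where the comparison becomes exact in the limit.

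\subsection{Applications}

Both cases of Theorem~\ref{thm:main} occur. Since all Schottky triangulations are rough isometric to the $3$-regular tree, connectivity of the FUSF is therefore not a rough isometry invariant even among quasi-transitive planar triangulations.

\begin{corollary}\label{cor:examples}
There are two simple planar triangulations, each with a free action of the free group of rank two having finitely many orbits, such that almost surely the FUSF of the first is connected and the FUSF of the second has infinitely many components.
\end{corollary}

\begin{proof}
There are Schottky groups of rank two whose limit sets have dimension arbitrarily close to $0$, and others with dimension arbitrarily close to $1$ \cite{McM}. Let $\Gamma_0$ be such a group, with dimension $\delta_0$, and let $K>1$. Curves defined over $\overline{\mathbb Q}$ are dense in moduli space, so the quotient surface of $\Gamma_0$ is $K$-quasiconformal to such a curve $S$. By the measurable Riemann mapping theorem, $S$ is the quotient surface of a Schottky group that is $K$-quasiconformally conjugate to $\Gamma_0$. The limit set of this group has dimension in $[\delta_0/K,K\delta_0]$, since $K$-quasiconformal maps are $1/K$-H\"older.

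By Belyi's theorem \cite{Bel}, $S$ is a holomorphic cover of the equilateral octahedron branched over at most three of its vertices. Pulling back the octahedron and refining once gives a simple equilateral triangulation of $S$. We lift it to the Schottky cover and apply Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:cayley}
There is a finite generating set of a free group whose Cayley graph is planar and has an FUSF with infinitely many components almost surely.
\end{corollary}

\begin{proof}
Let $G$ be the second triangulation of Corollary~\ref{cor:examples}, let $\Gamma$ be the group acting on it, and let $x_1,\dots,x_m$ represent the orbits of vertices. Let $\Gamma'$ be the free product of $\Gamma$ with the free group on $y_2,\dots,y_m$, and put $y_1=1$. Consider the Cayley graph of $\Gamma'$ with respect to
\[\{y_i^{-1}\gamma y_j:\gamma\in\Gamma,\ x_i\sim\gamma x_j\}.\]
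The map $\gamma x_j\mapsto\gamma y_j$ embeds $G$ in this graph, and the translates of the image, indexed by $\Gamma'/\Gamma$, cover all the edges. The incidence graph between these translates and the vertices is a tree: it is the Bass--Serre tree of the graph of groups with vertex groups $\Gamma$ and $\{1\}$ joined by $m$ edges. Thus the Cayley graph consists of copies of $G$ glued in a tree-like way at cut vertices, and in particular is connected and planar. Its FUSF restricts to the FUSF of $G$ on each copy, and a simple path between two vertices of a copy cannot leave that copy.
\end{proof}

\subsection{Spanning forests}\label{sec:forests}

The FUSF does not depend on the exhaustion and has a trivial tail \cite{BLPS}. It is therefore invariant and ergodic under any group of automorphisms with infinite orbits. On a unimodular random rooted graph of bounded degree it has either one or infinitely many components almost surely \cite{HN17,Tim}. This applies to $T_n$, rooted at a uniformly chosen orbit representative. To prove item 2 of Theorem~\ref{thm:main}, it is thus enough to show that the FUSF is not almost surely connected.

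Let $\Delta$ be the Laplacian of a connected graph, that is, the degree matrix minus the adjacency matrix. For a finite proper subset $A$ of the vertices we write $\tau(A)=\det\Delta(A,A)$. By the matrix-tree theorem, $\tau(A)$ counts the spanning trees of the graph obtained by identifying all the vertices outside $A$. We call these edge sets the \textbf{rooted forests} on $A$.

\subsection{Schottky groups}\label{sec:schottky}

A \textbf{Schottky group} of rank $g$ is specified by $2g$ Jordan curves bounding disjoint closed discs, arranged in pairs. It is generated by $g$ M\"obius transformations, each of which sends the exterior of one curve of a pair to the interior of the other. The group is free on these generators, its limit set $\Lambda$ is a Cantor set of zero area, and $\Omega/\Gamma$ is a closed surface of genus $g$. By Koebe's retrosection theorem, every closed Riemann surface of genus $g$ arises in this way. See \cite{Maskit} for background.

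Fix a point $o$ of hyperbolic $3$-space. We write $|\gamma|$ for word length and $\ell(\gamma)=d(o,\gamma o)$. Schottky groups are convex cocompact, so that $\ell(\gamma)\asymp|\gamma|$, and a theorem of Sullivan \cite{Sul} gives
\begin{equation}\label{eq:sullivan}
\delta=\inf\Big\{s>0:\sum_{\gamma\in\Gamma}e^{-s\ell(\gamma)}<\infty\Big\}.
\end{equation}

Let $T$ be a Schottky triangulation. The defining curves of $\Gamma$ project to $g$ disjoint simple closed curves in $\Omega/\Gamma$. After an isotopy, and after replacing $T$ by some $T_{n}$, we may assume that their lifts are simple cycles of $T$ and that no face meets two of these cycles. The cycles cut $\Omega$ into compact \textbf{pieces} $\gamma F$, $\gamma\in\Gamma$. Each piece is a sphere with $2g$ holes, and the pieces are arranged according to the Cayley tree of $\Gamma$.

A \textbf{chain} is a sequence of pieces $F_j=\gamma_jF$, where $(\gamma_j)_{j\in\Z}$ is a geodesic in the Cayley tree. We write $C_j$ for the cycle $F_{j-1}\cap F_j$, and say that a point is \textbf{beyond} $C_j$ if it lies in the component of $\hC\setminus C_j$ that contains the interior of $F_j$. The cycles $C_j$ shrink to a point $p\in\Lambda$ as $j\to-\infty$ and to a point $q\in\Lambda$ as $j\to+\infty$. Put $t_j=\sgn(j)\,d(\gamma_0o,\gamma_jo)$. There is a M\"obius coordinate $z$ with $z(p)=\infty$ and $z(q)=0$ such that, uniformly over all chains,
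\begin{equation}\label{eq:geometry}
t_j-t_i=d(\gamma_io,\gamma_jo)+O(1)\quad\text{for }i\le j,\qquad\text{and}\qquad |z|\asymp e^{-t_j}\quad\text{on }F_j.
\end{equation}
Indeed, by the Morse lemma the points $\gamma_jo$ follow the hyperbolic geodesic from $p$ to $q$ at bounded distance, which gives the first estimate. For a suitable scaling of $z$ it also shows that the maps $e^{t_j}z\circ\gamma_j$ lie in a fixed compact set of M\"obius transformations. These maps have their zeros and poles in $\Lambda$, so their moduli are bounded above and below on $F$.

\subsection{The exponent}

Let $T_n^N$ be the part of $T_n$ contained in the pieces $\gamma F$ with $|\gamma|\le N$, and let $\fF_N$ be its uniform spanning tree. We write $\cA(\gamma)$ for the event that the path in the tree between some two vertices of $F$ uses an edge of $\gamma F$.

\begin{theorem}[The exponent]\label{thm:exponent}
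Let $T$ be a Schottky triangulation and let $\eps>0$. For every sufficiently large $n$ there is a constant $K_n$ such that
\[K_n^{-1}e^{-(3/4+\eps)\ell(\gamma)}\le\P\big(\fF_N\in\cA(\gamma)\big)\le K_ne^{-(3/4-\eps)\ell(\gamma)}\]
whenever $|\gamma|>n^2$ and $N\ge2|\gamma|$.
\end{theorem}

Note that the mesh $n$ is fixed while the number of scales $|\gamma|$ is unbounded. In particular, the theorem is not implied by convergence to a scaling limit as $n\to\infty$.

\subsection{Related work and an outline of the proof}

The exponent $3/4$ is that of the probability that planar loop-erased random walk visits a given point. It was first computed rigorously, on $\Z^2$, by Kenyon \cite{Ken00}; see \cite{Masson} for other lattices. It suggests the following heuristic for Theorem~\ref{thm:main}: branches of the tree should resemble SLE$_2$ \cite{LSW}, which has dimension $5/4$, and such a curve should be able to hit $\Lambda$ when $5/4+\delta>2$. We do not use these results.

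Instead, Section~\ref{sec:counting} expresses the probability in Theorem~\ref{thm:exponent} through a Laplacian with monodromy $-1$. This device was used on $\Z^2$ by Lawler \cite{Law}, building on \cite{Ken00} and on Fomin's identity \cite{Fom}. The expression has two factors, one involving multivalued harmonic functions and the other a ratio of determinants.

We estimate the first factor in Section~\ref{sec:harmonic} by comparing the Dirichlet spaces of $T_n$ and $\Omega$. The comparison in \cite[Theorem 1.5]{Hut} holds up to constants, which is not enough to preserve exponents. We therefore pass through the equilateral surface, as suggested in \cite[Section 1.5]{Hut}, where affine extension multiplies energy by an exact constant. To reach arbitrarily many scales we use a blow-up argument of a kind familiar from geometric analysis \cite{Sim}. Work of Hutchcroft and Nachmias on spanning forests of multiply-connected maps is announced in \cite{Hut}; we are not aware that it has appeared.

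In Section~\ref{sec:det} we show that the second factor is determined by the first, once the first is known for every monodromy. This uses theorems of Kenyon \cite{Ken11} and Edrei \cite{Edr} on the location of zeros. The link between networks on a cylinder and Edrei's theorem also appears in the work of Lam and Pylyavskyy \cite{LaP}. Finally, in Section~\ref{sec:proofs} a branching process converts these first moment estimates into Theorem~\ref{thm:main}. As in \cite{PT}, disconnection occurs because a path in the tree has many branches of the graph through which to escape.

\section{Proof}

Throughout, $C$ and $c$ denote positive constants that do not depend on $n$, $\gamma$, or $N$.

\subsection{Counting pairs of crossings}\label{sec:counting}

Fix $n$, an element $\gamma$ with $k=|\gamma|\ge2$, and $N\ge2k$. Write $G=T_n^N$ and $L=\ell(\gamma)$. Choose a chain with $\gamma_0=1$ and $\gamma_k=\gamma$, so that $t_k=L$. Let $\partial$ be the set of vertices of $G$ on $C_1\cup C_k$, let $U$ be the set of vertices strictly between these two cycles, and let $U'$ be the set of remaining vertices. A \textbf{crossing} is a simple path from $C_1$ to $C_k$ whose interior vertices lie in $U$.

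Let $\vartheta$ be the deck transformation of the universal cover of $\hC\setminus\{p,q\}$ that increases $\arg z$ by $2\pi$. For $w\in\C\setminus\{0\}$, a \textbf{$w$-twisted function} on a subset of $\hC\setminus\{p,q\}$ is a complex function $h$ on its preimage with $h\circ\vartheta=wh$. The cycles $C_1$ and $C_k$ lift to the two sides of a strip, which we order in the direction of $\vartheta$. Choose a lift of every vertex of $G$, taking consecutive lifts on each of $C_1$ and $C_k$. The Laplacian then acts on twisted functions by the matrix
\[\Delta_w(x,y)=\deg_G(x)\mathbf 1(x=y)-\sum_{j\in\Z}w^j\,\mathbf 1(x\sim\vartheta^jy),\]
which is Hermitian when $|w|=1$. In that case $\Delta_w(U,U)$ is positive definite. Define
\[D(w)=\det\Delta_w(U,U),\qquad H_w=\Delta_w(C_1,U)\,\Delta_w(U,U)^{-1}\,\Delta_w(U,C_k).\]
A crossing has \textbf{winding} $j$ if it lifts to a path from a chosen lift to $\vartheta^j$ of a chosen lift. The following expansion is standard \cite{CIM,Fom}.

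\begin{lemma}\label{lem:expansion}
If $x_1<\dots<x_r$ are vertices of $C_1$ and $u_1<\dots<u_r$ are vertices of $C_k$, then
\begin{equation}\label{eq:expansion}
D(w)\det\big(H_w(x_i,u_j)\big)=\sum_\eta\sgn(\eta)\,w^{\wind(\eta)}\,\tau(U\setminus\eta).
\end{equation}
The sum is over systems $\eta$ of $r$ disjoint crossings from $\{x_i\}$ to $\{u_j\}$, $\sgn(\eta)$ is the sign of the induced permutation, and $\wind(\eta)$ is the total winding. If $r=2$, then $\sgn(\eta)(-1)^{\wind(\eta)}=1$ for every $\eta$.
\end{lemma}

\begin{proof}
By the Schur complement formula, the minor of $\Delta_w$ with rows $\{x_i\}\cup U$ and columns $\{u_j\}\cup U$ is $(-1)^r$ times the left side of \eqref{eq:expansion}. Each term in the permutation expansion of this minor consists of a system $\eta$ and a permutation of $U\setminus\eta$. Summing over the latter gives
\[(-1)^r\sgn(\eta)\,w^{\wind(\eta)}\det\Delta_w(U\setminus\eta,U\setminus\eta).\]
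No cycle in $U\setminus\eta$ winds around the annulus, so this last matrix is diagonally conjugate to its value at $w=1$. This proves \eqref{eq:expansion}.

When $r=2$, the lifted crossings from $x_1$ and $x_2$ end at points $v_1<v_2<\vartheta v_1$, since disjoint crossings of a strip preserve order. Hence $(v_1,v_2)$ is either $(\vartheta^ju_1,\vartheta^ju_2)$ or $(\vartheta^ju_2,\vartheta^{j+1}u_1)$ for some $j$. The winding is even in the first case and odd in the second.
\end{proof}

Let $W$ be the number of edge sets consisting of a pair $\eta$ of disjoint crossings together with a rooted forest on $U\setminus\eta$. Since $D(1)=\tau(U)$, Lemma~\ref{lem:expansion} gives
\begin{equation}\label{eq:Q}
Q:=\frac{W}{\tau(U)}=\frac{D(-1)}{D(1)}\sum_{x_1<x_2}\ \sum_{u_1<u_2}\det\big(H_{-1}(x_i,u_j)\big),
\end{equation}
and every term of the sum is non-negative. Let $b\le C2^n$ be the number of edges with an endpoint in $\partial$.

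\begin{lemma}\label{lem:counting}
We have $\P(\fF_N\in\cA(\gamma))\ge2^{-b}Q$. The probability that the path in $\fF_N$ between some two vertices of $F$ visits a vertex beyond $C_k$ is at most $C2^{b+n}kQ$.
\end{lemma}

\begin{proof}
Let $Z$ be the number of spanning trees of $G$. We first show that
\begin{equation}\label{eq:Z}
(C2^nk)^{-1}\tau(U)\tau(U')\le Z\le2^b\tau(U)\tau(U').
\end{equation}
Given a spanning tree, each component of its restriction to $U\cup U'$ is joined to $\partial$ by at least one edge of the tree. Keep one such edge for each component, and delete all the other edges that touch $\partial$. This produces rooted forests on $U$ and $U'$, and the operation is at most $2^b$-to-one. Conversely, fix a path of length at most $C2^nk$ from $C_1$ to $C_k$. Given rooted forests on $U$ and $U'$, add all but one edge of each of $C_1$ and $C_k$, and then an edge of the fixed path joining the two resulting components. This produces a spanning tree, and the operation is at most $C2^nk$-to-one.

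Now take an edge set counted by $W$, with crossings starting at $x_1$ and $x_2$, and a rooted forest on $U'$. Add all but one edge of $C_k$, and all but two edges of $C_1$, where the two omitted edges separate $x_1$ from $x_2$ in $C_1$. The result is a spanning tree in which the path from $x_1$ to $x_2$ uses an edge of $C_k\subset\gamma F$. This operation is injective, so the first claim follows from \eqref{eq:Z}.

Finally, suppose that a path in a spanning tree joins two vertices of $F$ and visits a vertex beyond $C_k$. The parts of the path before and after this vertex contain two disjoint crossings, whose interiors lie in different components of the restriction of the tree to $U$. Delete edges as in the first paragraph, except that for each of these two components we keep the first and last edges of its crossing. We obtain an edge set counted by $W$ and a rooted forest on $U'$. There are thus at most $2^bW\tau(U')$ such trees, and the second claim follows from \eqref{eq:Z}.
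\end{proof}

We call a sequence of triples $(n,\gamma,N)$ \textbf{admissible} if $n\to\infty$, $k\ge n^2$, and $N\ge2k$. We suppress the index of the sequence from the notation. Along such a sequence, factors of the form $C^nk$ are $e^{o(L)}$.

\subsection{Twisted harmonic Dirichlet functions}\label{sec:harmonic}

Let $s_1(H_w)\ge s_2(H_w)\ge\cdots$ be the singular values of $H_w$. In this section we prove the following.

\begin{prop}\label{prop:singular}
Let $0<\alpha\le1/2$ and $w=e^{2\pi i\alpha}$. Along every admissible sequence,
\[s_1(H_w)=e^{-\alpha L+o(L)}\qquad\text{and}\qquad s_2(H_{-1})=e^{-L/2+o(L)}.\]
\end{prop}

Fix $\alpha$ and $w$; constants may now depend on them. We identify a function on the vertices of $T_n$ with its piecewise-affine extension, which we call a function of \textbf{level} $n$. Such a function also has level $n+1$. On each face $f$ of $T_n$ we have
\begin{equation}\label{eq:isometry}
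\int_f|\nabla h|^2=\frac1{2\sqrt3}\sum_{e\subset f}|h(e^+)-h(e^-)|^2 .
\end{equation}
Dirichlet integrals are conformally invariant and may be computed in the coordinate $z$. On the other hand, $L^2$ norms will always refer to the flat metric in which the edges of $T$ have length one. On a finite union of pieces, the twisted functions of finite level are dense in the twisted Sobolev space $W^{1,2}$, and this remains true if zero boundary values are imposed on some of the boundary cycles. This is the usual density of finite element spaces; the cone points play no role since they have zero capacity.

We write $\cE_j(h)$ for the integral of $|\nabla h|^2$ over the part of the domain of $h$ that lies beyond $C_j$. Since $F_j$ is connected and contains a loop with monodromy $w\ne1$, we have the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
\int_{F_j}|h|^2\le C\int_{F_j}|\nabla h|^2
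\end{equation}
for twisted $h$. The constant is uniform because there are only finitely many triples $(F_{j-1},F_j,F_{j+1})$ modulo $\Gamma$.

We first show that free boundary conditions make $\Lambda$ invisible. A \textbf{test function} for a chain is a twisted function of finite level on $\Omega$ that vanishes outside the region between some two of the cycles $C_j$, and whose gradient is supported in finitely many pieces. It may take non-zero constant values near $\Lambda$.

\begin{lemma}\label{lem:removable}
Fix a chain, and let $R$ be either $\hC\setminus\{p,q\}$ or the part of this set beyond $C_1$. Let $h$ be a twisted, locally $W^{1,2}$ function on $R\cap\Omega$ with $\cE_j(h)<\infty$ for all $j$. Suppose that $\int\nabla h\cdot\nabla\bar g=0$ for every test function $g$ vanishing outside $R$. Then $h$ extends harmonically to $R$. On any punctured disc $\{0<|z|<\rho\}\subseteq R$ we have
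\begin{equation}\label{eq:fourier}
h=\sum_{\lambda\in\alpha+\Z}c_\lambda|z|^{|\lambda|}e^{i\lambda\arg z},\qquad
\int_{|z|<\rho}|\nabla h|^2=2\pi\sum_{\lambda\in\alpha+\Z}|\lambda|\,|c_\lambda|^2\rho^{2|\lambda|}.
\end{equation}
\end{lemma}

\begin{proof}
The set $\Lambda\cap R$ is covered by the Jordan domains that are cut off by those boundary cycles of the pieces $F_j$ that are not among the $C_j$. Let $B$ be one of these domains. Twisted functions on $B$ can be regarded as ordinary functions. Let $g$ have finite energy on $B\cap\Omega$, and let $M\ge2$. On each piece $F'\subset B$ at depth $M$ in $B$, replace $g$ by $m+\chi(g-m)$. Here $m$ is the mean of $g$ on $F'$, and $\chi$ is the level $0$ function equal to $1$ at the vertices of the cycle through which $F'$ is entered and to $0$ at all other vertices. Replace $g$ by the constant $m$ on all the descendants of $F'$, and call the resulting function $g_M$. By the ordinary Poincar\'e inequality on $F$, the energy of $g-g_M$ is at most a constant times the energy of $g$ at depths at least $M$, which tends to zero.

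This has two consequences. First, each $g_M$ is locally constant near $\Lambda$ and so extends to an element of $W^{1,2}(B)$, and hence so does $g$. Thus $h$ is locally $W^{1,2}$ on $R$. Second, using also the density of the functions of finite level, every smooth twisted function with compact support in $R$ is a limit in energy of test functions vanishing outside $R$. By Weyl's lemma, $h$ is harmonic on $R$. Expanding $h$ in a Fourier series in $\arg z$ gives \eqref{eq:fourier}, the terms that blow up at $0$ being excluded because the energy is finite.
\end{proof}

We now return to the graph $G$. The \textbf{potential} of a twisted function $\phi$ on the vertices of $C_1$ is the twisted function $h$ that equals $\phi$ on $C_1$, satisfies $\Delta_wh=0$ on $U$, and vanishes on and beyond $C_k$. It minimises the discrete energy among functions with these boundary values, and
\begin{equation}\label{eq:current}
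\Delta_wh|_{C_k}=-H_w^*\phi.
\end{equation}
Potentials satisfy the Caccioppoli inequality
\begin{equation}\label{eq:cacc}
\cE_j(h)\le C\int_{F_{j-1}}|h|^2\qquad\text{for }2\le j\le k.
\end{equation}
To see this, let $\chi$ be the level $0$ function equal to $1$ at the vertices of $T$ on or beyond $C_j$, and to $0$ at the others. For each edge $xy$ we have
\begin{multline*}
|\chi h(x)-\chi h(y)|^2=\operatorname{Re}\Big[\big(h(x)-h(y)\big)\overline{\big(\chi^2h(x)-\chi^2h(y)\big)}\Big]\\
+\big(\chi(x)-\chi(y)\big)^2\operatorname{Re}\big[h(x)\overline{h(y)}\big].
\end{multline*}
The first terms sum to zero because $\chi^2h$ is supported in $U$. The second terms vanish outside $F_{j-1}$ and sum to at most $C4^{-n}\sum_{x\in F_{j-1}}|h(x)|^2\le C\int_{F_{j-1}}|h|^2$. Together with \eqref{eq:isometry}, this gives \eqref{eq:cacc}.

\begin{lemma}[Blow-up]\label{lem:blowup}
Let $\beta>0$. Along an admissible sequence, let $h$ be the potential of some $\phi$, and let $j<k$ be an index with $j\to\infty$ and $\cE_j(h)=1$. Suppose that
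\begin{equation}\label{eq:maximal}
\cE_i(h)\le e^{2\beta(t_j-t_i)}
\end{equation}
for $1\le i\le j$, and that either $k-j\to\infty$ or $2^n\|H_w^*\phi\|\to0$. Then $\beta\ge\alpha$. If moreover \eqref{eq:maximal} holds for all $i\ge1$, then $\beta=|\lambda|$ for some $\lambda\in\alpha+\Z$.
\end{lemma}

\begin{proof}
Translate by $\gamma_j^{-1}$ and relabel the chain so that $F_j$ becomes $F_0=F$. Since the Cayley tree is locally finite, we may pass to a subsequence along which each piece of the chain is eventually constant. This defines a limit chain. Since $j\to\infty$ and $N\ge2k$, every piece is eventually contained in the domain of $h$.

By \eqref{eq:maximal} and \eqref{eq:poincare}, the functions $h$ are bounded in $W^{1,2}$ on each finite union of pieces. Along a further subsequence they converge to a twisted function $h_\infty$ on $\Omega$, weakly in $W^{1,2}$ and strongly in $L^2$ on each piece. By \eqref{eq:cacc}, $h_\infty$ does not vanish identically on $F_{-1}$. By lower semicontinuity, \eqref{eq:maximal}, and \eqref{eq:geometry},
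\begin{equation}\label{eq:growth}
\int_{|z|<\rho}|\nabla h_\infty|^2\le C\rho^{2\beta}
\end{equation}
for all $\rho\ge1$. If \eqref{eq:maximal} holds for all $i\geq 1$, then \eqref{eq:growth} holds for all $\rho>0$.

Let $g$ be a test function for the limit chain. Eventually $g$ has level $n$, it vanishes on the cycle carrying $\phi$, and every edge along which it varies lies in two faces of $G$. By \eqref{eq:isometry} and summation by parts,
\[\int\nabla h\cdot\nabla\bar g=\frac1{\sqrt3}\sum_x\Delta_wh(x)\,\overline{g(x)}.\]
Only the vertices of the cycle originally labelled $C_k$ contribute to this sum. It is therefore eventually zero if $k-j\to\infty$, and by \eqref{eq:current} it is at most $C2^n\|H_w^*\phi\|\sup|g|$ in any case. Thus Lemma~\ref{lem:removable} applies to $h_\infty$. Some coefficient $c_\lambda$ in \eqref{eq:fourier} is non-zero. Letting $\rho\to\infty$ in \eqref{eq:growth} gives $\beta\ge|\lambda|\ge\alpha$, and under the stronger hypothesis letting $\rho\to0$ gives $\beta\le|\lambda|$.
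\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:singular}]
We begin with the upper bound. Fix $0<\beta<\alpha$. Let $\phi$ be a unit vector with $\|H_w^*\phi\|=s_1(H_w)$, and let $h$ be its potential. Comparison with the extension of $\phi$ by zero gives $\cE_1(h)\le C$. Let $k'=k-\lceil\sqrt k\rceil$, and let $j$ maximise $e^{2\beta t_j}\cE_j(h)$ over $1\le j\le k'$. If $j\to\infty$ along a subsequence, then Lemma~\ref{lem:blowup} applied to $h/\sqrt{\cE_j(h)}$ gives $\beta\ge\alpha$, which is false. Hence $j$ is bounded, and by \eqref{eq:current}
\[s_1(H_w)^2\le C\cE_{k'}(h)\le Ce^{-2\beta t_{k'}}=e^{-2\beta L+o(L)}.\]
We conclude by letting $\beta\uparrow\alpha$.

We now turn to the lower bound. Let $r$ be the number of $\lambda\in\alpha+\Z$ with $|\lambda|=\alpha$, so that $r=1$ if $\alpha<1/2$ and $r=2$ if $\alpha=1/2$. Suppose for contradiction that $s_r(H_w)\le e^{-\beta'L}$ along a subsequence, for some $\beta'>\alpha$. Choose $\beta\in(\alpha,\beta')$ that is not of the form $|\lambda|$ with $\lambda\in\alpha+\Z$. We may assume that each piece of the chain is eventually constant. Let $R$ be the part of $\hC\setminus\{p,q\}$ beyond $C_1$ for the limit chain.

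Let $g\in W^{1,2}(F_1)$ be twisted and vanish on $\partial F_1\setminus C_1$. By Dirichlet's principle there is a unique twisted harmonic function of finite energy on $R$ that has the same trace as $g$ on $C_1$. Let $\kappa(g)\in\C^r$ be the vector of its coefficients $c_\lambda$ with $|\lambda|=\alpha$. The linear map $\kappa$ is continuous by \eqref{eq:fourier}. It is onto, since $g$ may be given the trace of any of the corresponding functions $|z|^{|\lambda|}e^{i\lambda\arg z}$. By density, there is an $r$-dimensional space $V$ of functions of some fixed level on which $\kappa$ is injective. Since $\kappa(g)$ depends only on the trace of $g$, the $L^2(C_1)$ norm is a norm on $V$.

By the min-max principle, for each sufficiently late term of the sequence there is a unit vector $g\in V$ whose restriction $\phi$ to the vertices of $C_1$ satisfies
\[\|H_w^*\phi\|\le s_r(H_w)\|\phi\|\le C2^{n}e^{-\beta'L}.\]
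Let $h$ be the potential of $\phi$. Comparison with $g$ gives $\cE_1(h)\le C$, while the trace inequality and \eqref{eq:poincare} give $\cE_1(h)\ge c$. Let $j$ maximise $e^{2\beta t_j}\cE_j(h)$ over all $j\ge1$. Then $j<k$ and $\cE_j(h)\ge ce^{-2\beta L}$, so that
\[2^n\|H_w^*\phi\|\big/\sqrt{\cE_j(h)}\le C4^ne^{-(\beta'-\beta)L}\to0.\]
By Lemma~\ref{lem:blowup} and the choice of $\beta$, the index $j$ must be bounded. Hence $\cE_i(h)\le Ce^{-2\beta t_i}$ for all $i\ge1$.

We now take a subsequential limit as in the proof of Lemma~\ref{lem:blowup}, but without translating. We may assume that $g$ converges to a unit vector $g_\infty\in V$. The limit $h_\infty$ has the same trace as $g_\infty$ on $C_1$, and is harmonic on $R$ by Lemma~\ref{lem:removable}. Its energy on $\{|z|<\rho\}$ is $O(\rho^{2\beta})$ as $\rho\to0$. Since $\beta>\alpha$, it follows from \eqref{eq:fourier} that $\kappa(g_\infty)=0$, contradicting the choice of $V$.
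\end{proof}

\subsection{The ratio of determinants}\label{sec:det}

\begin{prop}\label{prop:det}
Along every admissible sequence, $D(-1)/D(1)=e^{L/4+o(L)}$.
\end{prop}

We will deduce this from Proposition~\ref{prop:singular} by separating the zeros of $H_w$ from its poles. We use the following two results.

\begin{theorem}[Kenyon \cite{Ken11}]\label{thm:kenyon}
Consider a finite connected graph with positive conductances that is embedded in an annulus and has a non-contractible cycle. The determinant of its Laplacian with monodromy $w$ around the annulus is a Laurent polynomial in $w$ all of whose zeros in $\C\setminus\{0\}$ are real and positive.
\end{theorem}

\begin{theorem}[Edrei \cite{Edr}]\label{thm:edrei}
Let $(c_j)_{j\in\Z}$ be a non-zero summable sequence such that all minors of the matrix $(c_{j-i})_{i,j\in\Z}$ are non-negative. Then $\sum_jc_jw^j$ extends meromorphically to $\C\setminus\{0\}$, and all the zeros of the extension are real and negative.
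\end{theorem}

Write $\zeta=2-w-w^{-1}$, so that $\zeta=4\sin^2(\pi\alpha)$ when $w=e^{2\pi i\alpha}$. Let $S(w)$ be the sum of the entries of $H_w$.

\begin{lemma}\label{lem:zeros}
There are finitely many numbers $a_i>0$ and $b_i\in(0,1/4]$ such that, for $|w|=1$,
\begin{equation}\label{eq:products}
\frac{D(w)}{D(1)}=\prod_i(1+a_i\zeta),\qquad
\left|\frac{D(w)S(w)}{D(1)S(1)}\right|^2=\prod_i(1-b_i\zeta).
\end{equation}
If moreover $w\ne-1$, then every entry of $H_w$ has modulus at most $C|S(w)|$, where $C$ depends only on $w$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:kenyon} to the part of $G$ in the closed annulus between $C_1$ and $C_k$, giving conductance $t$ to the edges of these two cycles. The twisted Laplacian of a cycle has determinant $\zeta$. Hence the determinant for this network, divided by $t^{|\partial|}$, converges to $\zeta^2D(w)$ as $t\to\infty$. By Hurwitz's theorem, all the zeros of $D$ in $\C\setminus\{0\}$ are positive. Since $D(w)=D(1/w)$ and $D(1)>0$, it follows that $D$ is a polynomial in $\zeta$ with negative zeros. This gives the first formula.

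For non-negative functions $\mu$ on $C_1$ and $\nu$ on $C_k$, put
\[P_{\mu,\nu}(w)=D(w)\sum_{x,u}\mu(x)H_w(x,u)\nu(u).\]
By \eqref{eq:expansion} this is a Laurent polynomial with non-negative coefficients. We claim that it either vanishes identically or has no zeros in $\C\setminus(-\infty,0]$.

For vertices $x$ and $u$ on the two sides of the strip, let $\widetilde H(x,u)$ be the total weight of the walks from $x$ to $u$ whose interior vertices lie in the preimage of $U$. Here the weight of a walk is the product of the reciprocals of the degrees along its interior. For $|w|=1$ we have the absolutely convergent expansion
\[H_w(x,u)=\sum_{j\in\Z}\widetilde H(x,\vartheta^ju)\,w^j.\]
Suppose that we allow only walks whose interiors lie in a given finite set. The proof of Lemma~\ref{lem:expansion} then shows that all the minors of the resulting matrix are non-negative, because disjoint crossings of a strip preserve order. Exhausting the strip, we see that the same holds for $\widetilde H$. Since the chosen lifts on each side are consecutive, multilinearity of the determinant shows that the sequence $c_j=\sum_{x,u}\mu(x)\widetilde H(x,\vartheta^ju)\nu(u)$ either vanishes or satisfies the hypotheses of Theorem~\ref{thm:edrei}. In the latter case, every zero of $P_{\mu,\nu}$ in $\C\setminus\{0\}$ is either negative or a zero of $D$. The zeros of $D$ are positive, and $P_{\mu,\nu}$ cannot vanish at a positive number. This proves the claim.

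Taking $\mu=\nu=\mathbf 1$, we see that $D(w)S(w)/(D(1)S(1))$ is a power of $w$ times a product of factors $1-\xi+\xi w$ with $0<\xi<1$. On the unit circle $|1-\xi+\xi w|^2=1-\xi(1-\xi)\zeta$, which gives the second formula.

Finally, fix $x\in C_1$ and $\nu$ with $P_{\mathbf 1,\nu}\not\equiv0$. The function $f=P_{\mathbf 1_x,\nu}/P_{\mathbf 1,\nu}$ is holomorphic on $\C\setminus(-\infty,0]$ and has $f(1)\in[0,1]$. It omits every value $t>1$, by the claim applied to $\mu=t\mathbf 1-\mathbf 1_x$. By Montel's theorem, the family of all functions with these properties is locally bounded. Hence $|P_{\mathbf 1_x,\nu}(w)|\le C|P_{\mathbf 1,\nu}(w)|$, and this holds trivially if $P_{\mathbf 1,\nu}\equiv0$. Taking $\nu=\mathbf 1_u$ and then arguing in the same way in the second variable completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:det}]
With the notation of \eqref{eq:products}, consider the functions
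\[A(\zeta)=\frac1L\sum_i\log(1+a_i\zeta),\qquad B(\zeta)=-\frac1{2L}\sum_i\log(1-b_i\zeta).\]
They are holomorphic on $\C\setminus(-\infty,0]$ and $\C\setminus[4,\infty)$ respectively, and non-negative on $(0,4)$. We must show that $A(4)\to1/4$.

The quantity $S(1)$ is the effective conductance between $C_1$ and $C_k$, so it lies between $(C2^nk)^{-1}$ and $C2^n$. For $0<\alpha<1/2$, Lemma~\ref{lem:zeros} shows that $|S(e^{2\pi i\alpha})|$ and $s_1(H_{e^{2\pi i\alpha}})$ agree up to a factor $e^{o(L)}$. By Proposition~\ref{prop:singular}, we therefore have
\begin{equation}\label{eq:sum}
A(\zeta)+B(\zeta)=-\frac1L\log\left|\frac{S(e^{2\pi i\alpha})}{S(1)}\right|\longrightarrow\alpha
\qquad\text{for }\zeta=4\sin^2(\pi\alpha)\in(0,4).
\end{equation}
In particular $A'(1)\le A(1)$ and $B'(1)\le B(2)$ are bounded, where we have used the concavity of $A$ and the convexity of $B$. Comparing the sums term by term, $|A'|$ is at most a constant times $A'(1)$ on each compact subset of its domain, and $|A'|\le A'(1)$ on $\{\operatorname{Re}\zeta\ge1\}$. Similarly, $|B'|$ is at most a constant times $B'(1)$ on each compact subset of its domain, and $|B'|\le B'(1)$ on $\{\operatorname{Re}\zeta\le1\}$. Every subsequence thus has a further subsequence along which $A$ and $B$ converge locally uniformly. The limits $A_\infty$ and $B_\infty$ grow at most linearly in the respective half-planes.

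The relation $\zeta=4\sin^2(\pi\alpha)$ identifies $\{0<\operatorname{Re}\alpha<1/2\}$ conformally with the intersection of the two domains, and there $A_\infty+B_\infty=\alpha$ by \eqref{eq:sum}. The relation is invariant under $\alpha\mapsto-\alpha$ and under $\alpha\mapsto1-\alpha$. Hence, as functions of $\zeta$, $\alpha^2$ extends holomorphically to $\C\setminus[4,\infty)$ and $\alpha(1-\alpha)$ extends holomorphically to $\C\setminus(-\infty,0]$. Both are $O(\log^2|\zeta|)$ at infinity. It follows that
\[E=A_\infty-\alpha(1-\alpha)=\alpha^2-B_\infty\]
defines an entire function of at most linear growth. Since $E(0)=0$, we have $E(\zeta)=m\zeta$ for some real $m$. As $A_\infty\ge0$ on the positive axis we have $m\ge0$, and as $B_\infty\le0$ on the negative axis we have $m\le0$. Thus $E\equiv0$, and $A_\infty(4)=\frac12(1-\frac12)=\frac14$.
\end{proof}

\subsection{Proof of the main theorems}\label{sec:proofs}

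\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
The sum in \eqref{eq:Q} is the sum of the entries of the second exterior power of $H_{-1}$. These entries are non-negative and there are at most $C16^n$ of them, so the sum is within a factor $C16^n$ of $s_1(H_{-1})s_2(H_{-1})$. By Propositions~\ref{prop:singular} and~\ref{prop:det},
\[Q=e^{L/4}\,e^{-L/2}\,e^{-L/2}\,e^{o(L)}=e^{-3L/4+o(L)}\]
along every admissible sequence. Consequently, for all sufficiently large $n$ we have $|\log Q+3L/4|\le\eps L/2$ whenever $k\ge n^2$ and $N\ge2k$, since otherwise the exceptions would form an admissible sequence.

The lower bound now follows from the first part of Lemma~\ref{lem:counting}. A path from $F$ that uses an edge of $\gamma F$ visits a vertex beyond $C_{k-1}$. The upper bound therefore follows from the second part of that lemma applied to $\gamma_{k-1}$, using that $\ell(\gamma_{k-1})=L+O(1)$ and $k\asymp L$.
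\end{proof}

One more lemma is needed to deduce Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:branching}
Fix $n$, and suppose that the FUSF $\fF$ of $T_n$ is connected almost surely. Then $\P(\fF_N\in\cA(\gamma))\to\P(\fF\in\cA(\gamma))$ as $N\to\infty$ for each $\gamma$, and $\sum_{|\gamma|=k}\P(\fF\in\cA(\gamma))$ grows at most polynomially in $k$.
\end{lemma}

\begin{proof}
Couple the trees so that, almost surely, $\fF_N$ eventually agrees with $\fF$ on each finite set of edges. Since $\fF$ is connected, the path in $\fF_N$ between two given vertices is eventually equal to the path between them in $\fF$. This proves the first claim.

For $\gamma\ne1$, let $C(\gamma)$ be the cycle separating $\gamma F$ from its parent, and let $E(\gamma)$ be the set of edges of $\gamma F$ and of its descendants. Given a spanning tree, let $\pi^+(\gamma)$ and $\pi^-(\gamma)$ be the partitions of the vertices of $C(\gamma)$ induced by the parts of the tree inside and outside $E(\gamma)$ respectively. Suppose that two spanning trees of $T_n^N$ induce the same pair of partitions. Then the inside of one and the outside of the other again form a spanning tree, with the same partitions. Hence $\fF_N\cap E(\gamma)$ and $\fF_N\setminus E(\gamma)$ are conditionally independent given $\pi^\pm(\gamma)$. In our coupling the partitions for $\fF_N$ are eventually those for $\fF$, so the same conditional independence holds for $\fF$.

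Fix vertices $x,y\in F$ and let $\eta$ be the path between them in $\fF$. Let $M(\gamma)$ be the set of pairs of endpoints of the maximal non-trivial subpaths of $\eta$ contained in $E(\gamma)$. These endpoints lie on $C(\gamma)$. The \textbf{type} of $\gamma$ consists of its last letter together with the translate by $\gamma^{-1}$ of $(\pi^+(\gamma),\pi^-(\gamma),M(\gamma))$. There are finitely many types. The type of $\gamma$ and the configuration $\gamma^{-1}(\fF\cap E(\gamma))$ determine the types of all the descendants of $\gamma$.

Let $\cG_k$ be the $\sigma$-algebra generated by the part of $\fF$ outside $\bigcup_{|\gamma|=k}E(\gamma)$ and by the partitions $\pi^+(\gamma)$ with $|\gamma|=k$. These data determine the tree obtained by contracting the edges of $\fF$ in this union, and hence determine the part of $\eta$ outside the union. It follows that the types in the first $k$ generations are $\cG_k$-measurable. Now let $|\gamma|=k$, and condition on $\cG_k$ and on $\fF\setminus E(\gamma)$. By the conditional independence above and the $\Gamma$-invariance of $\fF$, the conditional law of $\gamma^{-1}(\fF\cap E(\gamma))$ depends only on the type of $\gamma$. In particular, the configurations $\fF\cap E(\gamma)$ with $|\gamma|=k$ are conditionally independent given $\cG_k$.

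Thus the elements $\gamma$ with $M(\gamma)\ne\emptyset$ form a multi-type Galton--Watson process with finitely many types and bounded offspring. It dies out almost surely, because $\eta$ is finite. Restrict its mean matrix to the types that occur with positive probability. If this matrix had spectral radius greater than one, then so would one of its irreducible blocks, and the process would survive with positive probability \cite[Chapter II]{Har}. The spectral radius is therefore at most one, so the expected size of generation $k$ is at most polynomial in $k$. If $\eta$ uses an edge of $\gamma F$ then $M(\gamma)\ne\emptyset$, and we conclude by summing over $x$ and $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\eps>0$ with $2\eps<|\delta-3/4|$, and let $n$ be large enough for Theorem~\ref{thm:exponent} to hold. Let $\fF$ be the FUSF of $T_n$.

Suppose that $\delta<3/4$. If none of the events $\cA(\gamma)$ with $|\gamma|=k$ occurs, then all the vertices of $F$ are connected to each other in $\fF_N\cap T_n^{k-1}$. This last event depends on finitely many edges, so we may let $N\to\infty$ to obtain, for $k>n^2$,
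\[\P(\text{the vertices of $F$ are not all connected in }\fF)\le K_n\sum_{|\gamma|=k}e^{-(3/4-\eps)\ell(\gamma)}.\]
The right side tends to zero as $k\to\infty$ by \eqref{eq:sullivan}. By invariance, the vertices of each piece almost surely lie in a single component. Since adjacent pieces share vertices, $\fF$ is connected almost surely.

Now suppose that $\delta>3/4$, and suppose for contradiction that $\fF$ is connected almost surely. By Lemma~\ref{lem:branching} and Theorem~\ref{thm:exponent}, the sum $\sum_{|\gamma|=k}e^{-(3/4+\eps)\ell(\gamma)}$ grows at most polynomially in $k$. Since $\ell(\gamma)\asymp|\gamma|$, it follows that
\[\sum_{\gamma\in\Gamma}e^{-(3/4+2\eps)\ell(\gamma)}<\infty,\]
which contradicts \eqref{eq:sullivan}. By the facts recalled in Section~\ref{sec:forests}, $\fF$ has infinitely many components almost surely.
\end{proof}

{\small
\begin{thebibliography}{99}

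\bibitem{AHNR} O.~Angel, T.~Hutchcroft, A.~Nachmias, and G.~Ray. Hyperbolic and parabolic unimodular random maps. \emph{Geom. Funct. Anal.}, 28(4):879--942, 2018.

\bibitem{Bel} G.~V. Belyi. On Galois extensions of a maximal cyclotomic field. \emph{Math. USSR Izv.}, 14:247--256, 1980.

\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres, and O.~Schramm. Uniform spanning forests. \emph{Ann. Probab.}, 29(1):1--65, 2001.

\bibitem{BGV} B.~Bursics, J.~Greb\'ik, and Z.~Vidny\'anszky. A counterexample to the subgraphings approximate the cost problem. arXiv:2611.20262, 2026.

\bibitem{CIM} E.~B. Curtis, D.~Ingerman, and J.~A. Morrow. Circular planar graphs and resistor networks. \emph{Linear Algebra Appl.}, 283:115--150, 1998.

\bibitem{Edr} A.~Edrei. On the generating function of a doubly infinite, totally positive sequence. \emph{Trans. Amer. Math. Soc.}, 74:367--383, 1953.

\bibitem{Fom} S.~Fomin. Loop-erased walks and total positivity. \emph{Trans. Amer. Math. Soc.}, 353(9):3563--3583, 2001.

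\bibitem{Har} T.~E. Harris. \emph{The Theory of Branching Processes}. Springer, 1963.

\bibitem{Hut} T.~Hutchcroft. Harmonic Dirichlet functions on planar graphs. \emph{Discrete Comput. Geom.}, 61:479--506, 2019. arXiv:1707.07751.

\bibitem{HN17} T.~Hutchcroft and A.~Nachmias. Indistinguishability of trees in uniform spanning forests. \emph{Probab. Theory Related Fields}, 168:113--152, 2017.

\bibitem{HN19} T.~Hutchcroft and A.~Nachmias. Uniform spanning forests of planar graphs. \emph{Forum Math. Sigma}, 7:e29, 2019.

\bibitem{Ken00} R.~Kenyon. The asymptotic determinant of the discrete Laplacian. \emph{Acta Math.}, 185(2):239--286, 2000.

\bibitem{Ken11} R.~Kenyon. Spanning forests and the vector bundle Laplacian. \emph{Ann. Probab.}, 39(5):1983--2017, 2011.

\bibitem{LaP} T.~Lam and P.~Pylyavskyy. Total positivity in loop groups, I: Whirls and curls. \emph{Adv. Math.}, 230(3):1222--1271, 2012.

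\bibitem{Law} G.~F. Lawler. The probability that planar loop-erased random walk uses a given edge. \emph{Electron. Commun. Probab.}, 19:no.~51, 2014.

\bibitem{LSW} G.~F. Lawler, O.~Schramm, and W.~Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. \emph{Ann. Probab.}, 32(1B):939--995, 2004.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{Maskit} B.~Maskit. \emph{Kleinian Groups}. Springer, 1988.

\bibitem{Masson} R.~Masson. The growth exponent for planar loop-erased random walk. \emph{Electron. J. Probab.}, 14:1012--1073, 2009.

\bibitem{McM} C.~T. McMullen. Hausdorff dimension and conformal dynamics, III: Computation of dimension. \emph{Amer. J. Math.}, 120(4):691--721, 1998.

\bibitem{Pem} R.~Pemantle. Choosing a spanning tree for the integer lattice uniformly. \emph{Ann. Probab.}, 19(4):1559--1574, 1991.

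\bibitem{PT} G.~Pete and \'A.~Tim\'ar. The free uniform spanning forest is disconnected in some virtually free groups, depending on the generator set. \emph{Ann. Probab.}, 50(6):2218--2243, 2022. arXiv:2006.06387.

\bibitem{Sim} L.~Simon. Asymptotics for a class of non-linear evolution equations, with applications to geometric problems. \emph{Ann. of Math. (2)}, 118(3):525--571, 1983.

\bibitem{Sul} D.~Sullivan. The density at infinity of a discrete group of hyperbolic motions. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 50:171--202, 1979.

\bibitem{Tim} \'A.~Tim\'ar. Indistinguishability of the components of random spanning forests. \emph{Ann. Probab.}, 46(4):2221--2242, 2018.

\end{thebibliography}
}

\end{document}
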